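\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathrsfs,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{claim}[thm]{Claim}
\newtheorem{construction}[thm]{Construction}
\newtheorem{example}[thm]{Example}
\newtheorem{notation}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{thm}
\setlist[enumerate]{label=(\thethm.\arabic*), leftmargin=*,
  before={\setcounter{enumi}{\value{equation}}},
  after={\setcounter{equation}{\value{enumi}}}}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
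\DeclareMathOperator{\vol}{vol}
\newcommand{\bB}{\mathbb B}
\newcommand{\bC}{\mathbb C}
\newcommand{\bN}{\mathbb N}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\sO}{\mathscr O}
\newcommand{\sT}{\mathscr T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\what}{\widehat}
\renewcommand{\phi}{\varphi}

\title[Near-equality in the Miyaoka-Yau inequality]{Near-equality in the
Miyaoka-Yau inequality and fillings of ball quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the canonically polarised klt pairs with standard coefficients and
bounded volume that come close to equality in the $\bQ$-Miyaoka-Yau inequality.
Under a mild condition in codimension two, which is not needed for surfaces, all
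of them arise from finitely many ball quotients of finite volume by modifying
the cusps.  This is an algebro-geometric counterpart of the
J\o rgensen-Thurston theorem on hyperbolic three-manifolds.  As an application,
we characterise the varieties that are birational to a ball quotient, compact or
not.  Examples show that every lattice occurs and that the bound on the volume
cannot be dropped.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main result of this paper}

By a \emph{standard pair} we mean a projective klt pair $(X,\Delta)$ of
dimension $n\ge2$ such that $K_X+\Delta$ is ample and all coefficients of
$\Delta$ have the form $1-\frac1m$, with $m\in\bN$.  The case $\Delta=0$ is
allowed.  The \emph{volume} and the \emph{defect} of a standard pair are the
rational numbers
\begin{align*}
  \vol(X,\Delta) &:= [K_X+\Delta]^n,\\
  \delta(X,\Delta) &:= \bigl(2(n+1)\cdot\what c_2(X,\Delta)
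     -n\cdot\what c_1(X,\Delta)^2\bigr)\cdot[K_X+\Delta]^{n-2},
\end{align*}
where $\what c_\bullet$ are the $\bQ$-Chern classes.  Yau's uniformisation
theorem \cite{Yau77} was extended to klt varieties by Greb, Kebekus, Peternell
and Taji \cite{GKPT19,GKPT20}, and later to pairs.

\begin{thm}[\cite{GKPT20,GT22,CGG24}]\label{thm:known}
  The defect of a standard pair is non-negative.  It vanishes if and only if the
  pair is the quotient of the unit ball $\bB^n$ by a co-compact lattice in
  $\PU(n,1)$.  \qed
\end{thm}

For manifolds the defect is an integer.  For singular spaces it can be positive
and arbitrarily small, and Theorem~\ref{thm:known} says nothing about this case.
Our main result shows that a small defect already forces exact uniformisation,
provided that lattices with cusps are admitted.  Given any lattice
$\Gamma<\PU(n,1)$, write $X_\Gamma$ for the Baily-Borel compactification of
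$\bB^n/\Gamma$, which adds finitely many points, and $\Delta_\Gamma$ for the
orbifold branch divisor.

\begin{defn}[Filling]
  A standard pair $(X,\Delta)$ is a \emph{filling} of $\bB^n/\Gamma$ if there is
  a birational morphism $X\to X_\Gamma$ that restricts to an isomorphism between
  $(X,\Delta)$ and $(X_\Gamma,\Delta_\Gamma)$ over $\bB^n/\Gamma$.
\end{defn}

We call a pair \emph{simple in codimension two} if, away from a closed subset of
codimension three, it has a log resolution whose exceptional divisors all have
log discrepancy at most one.

\begin{thm}[Uniformisation near equality]\label{thm:main}
  For every $n\ge2$ and $v>0$ there are a number $\eps>0$ and finitely many
  lattices $\Gamma_1,\dots,\Gamma_k<\PU(n,1)$ with the following property.  Let
  $(X,\Delta)$ be an $n$-dimensional standard pair with
  $$
  \vol(X,\Delta)\le v \quad\text{and}\quad \delta(X,\Delta)<\eps.
  $$
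  If $n\ge3$, assume that it is simple in codimension two.  Then $(X,\Delta)$ is
  a filling of one of the quotients $\bB^n/\Gamma_i$.
\end{thm}

No bound on the Cartier index or on the discrepancies is assumed, and the pairs
in question do not form a bounded family.  The statement should be compared with
the theorem of J\o rgensen and Thurston \cite[Chap.~5]{Thu79}, by which all
hyperbolic three-manifolds of bounded volume are Dehn fillings of finitely many.
In Theorem~\ref{thm:main}, the hyperbolic structure is itself part of the
conclusion.

\begin{rem}[The condition in codimension two]
  A klt variety without boundary is simple in codimension two unless it has a
  stratum of $A_{2k}$-singularities whose monodromy reverses the Dynkin diagram.
  Indeed, the minimal resolution in codimension two is a log resolution unless
  monodromy exchanges the two middle curves of a symmetric chain.  Their log
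  discrepancy is the reciprocal of an integer.  It is therefore either one, or
  small enough to allow blowing up their intersection.

  The condition enters only in Proposition~\ref{prop:deform}.  We expect it to
  be unnecessary, but have not been able to remove it.
\end{rem}

If $\eps$ may depend on an open subset of $X$, no such condition is needed.

\begin{thm}[Compactifications of a fixed variety]\label{thm:fixed}
  For every smooth, quasi-projective variety $U$ there is a number $\eps>0$ such
  that the following holds.  If $(X,\Delta)$ is a standard pair with
  $\delta(X,\Delta)<\eps$, and if $X\setminus\supp\Delta$ contains $U$ as an
  open subset, then $(X,\Delta)$ is a filling of a ball quotient.
\end{thm}

Both proofs argue by contradiction and do not give explicit values for $\eps$.

\subsection{Application: a birational characterisation of ball quotients}

By Example~\ref{ex:fill}, every lattice has fillings of arbitrarily small
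defect.  Together with Theorem~\ref{thm:fixed}, this shows that Chern numbers of
compact klt pairs detect all lattices, co-compact or not.

\begin{cor}[Varieties birational to ball quotients]
  A variety of dimension $n\ge2$ is birational to $X_\Gamma$ for some lattice
  $\Gamma<\PU(n,1)$ if and only if it has a smooth, dense, open subset $U$ with
  $$
  \inf\bigl\{\delta(X,\Delta) \mid (X,\Delta)\text{ standard, }
  U\subseteq X\setminus\supp\Delta\text{ open}\bigr\}=0.  \eqno\qed
  $$
\end{cor}

\subsection{Application: a gap theorem}

A birational morphism from a variety of Picard number one onto a normal
projective variety is an isomorphism, and cusps are not klt.
Theorem~\ref{thm:main} therefore gives the following.

\begin{cor}[Gap for Picard number one]
  In the setting of Theorem~\ref{thm:main}, assume that $X$ has Picard number
  one.  Then $\delta(X,\Delta)=0$, and $(X,\Delta)$ is a compact ball quotient.
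  \qed
\end{cor}

There is no gap in general, even without boundary.  Example~\ref{ex:volume}
constructs klt surfaces of arbitrarily small positive defect that are not
fillings.  In particular, the number $\eps$ of Theorem~\ref{thm:main} must
depend on $v$.

\subsection{Relation to earlier work}

The known numerical characterisations of non-compact ball quotients start from
an exact logarithmic equality; see \cite{DC22,CCP26} and the references there.
Closing a given complex hyperbolic cusp has been studied by Hummel-Schroeder
\cite{HS96}, and for K\"ahler-Einstein metrics by Biquard-Guenancia \cite{BG22};
see also \cite{FHJ24}.  Theorem~\ref{thm:main} is a converse to constructions of
this type.  Note that it concerns the defect itself.  The ratio $\delta/\vol$ can
be arbitrarily small even for simply connected smooth surfaces \cite{RU15}.

Several ideas in the proof are borrowed.  The Higgs bundle $\sO\oplus\sT$ is
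Simpson's \cite{Sim88}, and is also the main tool of \cite{GKPT19,GKPT20}.
Lemma~\ref{lem:L1} follows Guenancia \cite{Gue16}.  Lower bounds for singular
K\"ahler-Einstein metrics were derived from such integral estimates in
\cite{CCH25}.  Moving a sequence of pairs into one birational class and taking
the limit of their coefficients is the method of Alexeev \cite{Ale94} and
Hacon-McKernan-Xu \cite{HMX13}.  Our completeness argument adapts an estimate of
Mok-Yau \cite{MY83}.

\subsection{Structure of the paper}

Section~\ref{sec:notation} fixes notation and introduces \emph{frames}, which
allow us to compare different pairs on one open set $U$.

\subsubsection*{Part~\ref{part:1}}

Section~\ref{sec:curv} uses Hermitian Yang-Mills metrics on Higgs bundles to
show that the defect controls how far the K\"ahler-Einstein metric is from being
hyperbolic.  Section~\ref{sec:est} proves estimates that depend on the frame
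only.  A sequence of framed pairs whose defects tend to zero thus produces an
incomplete hyperbolic metric on $U$.  Section~\ref{sec:limit}, which is the main
part of the paper, shows that this metric comes from a lattice.

\subsubsection*{Part~\ref{part:2}}

Section~\ref{sec:deform} moves pairs from one frame to another.
Section~\ref{sec:proof} proves Theorems~\ref{thm:main} and \ref{thm:fixed}.
Section~\ref{sec:ex} contains the examples.

\section{Notation and elementary facts}\label{sec:notation}

\subsection{Global conventions}

We work over $\bC$ and use the terminology of \cite{KM98}.  A \emph{valuation}
is a prime divisor $\nu$ on some normal birational model, and
$A_{X,\Delta}(\nu)$ is its log discrepancy.  For a rational $k$-canonical form
$s$, put
$$
\lambda_\nu(s):=1+\tfrac1k\cdot\ord_\nu(s).
$$
A standard pair is an orbifold away from a subset of codimension three; see
\cite{CGG24} for this fact and for the $\bQ$-Chern classes.  We write
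$dd^c=\frac{i}{2\pi}\partial\bar\partial$ and $\square_\omega=\tr_\omega dd^c$.
The Euclidean volume form of a chart is $dV$.  A K\"ahler metric is
\emph{hyperbolic} if it is locally isomorphic to
$\omega_\bB:=-(n+1)\,dd^c\log(1-|z|^2)$.

\begin{fact}[Volumes of divisors]\label{fact:vol}
  Let $P$ and $G$ be $\bR$-divisors on a projective manifold, with $P$ big and
  nef.
  \begin{enumerate}
  \item\label{il:diff} We have $\vol(P+tG)=P^n+nt\cdot P^{n-1}\cdot G+o(t)$, by
    \cite[Thm.~A]{BFJ09}.
  \item\label{il:null} If $G\ge0$ and $P^{n-1}\cdot G=0$, then $\vol(P+G)=P^n$.
    This follows from \ref{il:diff} and concavity of $\vol^{1/n}$.
  \item\label{il:mass} If a closed positive current $\Theta\in c_1(G)$ has
    locally bounded potentials on a Zariski-open set $U$, then
    $\int_U\Theta^n\le\vol(G)$, by \cite{BEGZ10}.  \qed
  \end{enumerate}
\end{fact}

\subsection{Volume forms}

Let $\mu$ be a volume form on a Zariski-open set, and let $\nu=\{y=0\}$ be a
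divisor on a smooth model.  We say that $\mu$ has \emph{order} $b$ along $\nu$
if, near general points of $\nu$, the function $\log(|y|^2\mu/dV)-b\log|y|^2$ is
plurisubharmonic with vanishing generic Lelong number.

\begin{fact}[K\"ahler-Einstein metrics, \cite{EGZ09}]\label{fact:KE}
  A standard pair carries a unique closed positive current
  $\omega\in c_1(K_X+\Delta)$ with bounded potentials that solves the
  K\"ahler-Einstein equation of the pair.  On
  $X_{\mathrm{reg}}\setminus\supp\Delta$, this is a K\"ahler metric of volume
  $\vol(X,\Delta)$ with $\Ric\omega=-\omega$.  The form $\omega^n$ has order
  $A_{X,\Delta}(\nu)$ along every $\nu$.  \qed
\end{fact}

\begin{fact}[Ball quotients, \cite{BB66,Mum77,Mok12,Wan72}]\label{fact:BB}
  Let $\Gamma<\PU(n,1)$ be a lattice, $n\ge2$.  The pair
  $(X_\Gamma,\Delta_\Gamma)$ is projective and log canonical, its non-klt points
  are the cusps, and $L_\Gamma:=K_{X_\Gamma}+\Delta_\Gamma$ is ample.  The
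  hyperbolic volume form has order $A_{X_\Gamma,\Delta_\Gamma}(\nu)$ along every
  $\nu$.  Sections of multiples of $L_\Gamma$ that vanish at the cusps have
  bounded hyperbolic norm.  Up to conjugation, only finitely many lattices
  satisfy $L_\Gamma^n\le v$.  \qed
\end{fact}

A \emph{subsolution} on a complex manifold is a volume form $\mu$, locally equal
to $e^\phi dV$ with $\phi$ bounded and plurisubharmonic, such that
$(dd^c\phi)^n\ge\mu$.  The next statements are standard consequences of the
comparison principle and the convergence theorems of \cite{BT82}.

\begin{fact}[Subsolutions]\label{fact:sub}
  On a polydisc, every subsolution is bounded by the volume form of the complete
  K\"ahler-Einstein metric.  The maximum of two subsolutions and the regularised
  limit of an increasing sequence of subsolutions are subsolutions.  A manifold
  that admits a subsolution therefore admits a largest one.  \qed
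\end{fact}

\subsection{Frames}

Let $Z$ be a projective manifold, $D=\sum D_j$ a reduced snc divisor and
$U:=Z\setminus D$.  A valuation is \emph{toroidal} if $A_{Z,D}(\nu)=0$.  These
are the primitive vectors in the cone complex of $(Z,D)$.  Only finitely many of
them satisfy a given upper bound on $\nu(D)$.

\begin{notation}
  For a standard pair $(X,\Delta)$, set $c_{X,\Delta}(\nu):=A_{X,\Delta}(\nu)$
  if $\nu$ is a divisor on $X$, and $c_{X,\Delta}(\nu):=0$ otherwise.  This
  function takes values in the compact set $\{0\}\cup\{1,\frac12,\frac13,\dots\}$.
\end{notation}

\begin{lem}\label{lem:tor}
  Let $(X,\Delta)$ be a standard pair such that $U$ is open in
  $X\setminus\supp\Delta$.
  \begin{enumerate}
  \item\label{il:tor1} Every valuation centred outside $U$ with
    $A_{X,\Delta}(\nu)\le1$ is toroidal.  This applies to the prime divisors
    contained in $X\setminus U$.
  \item\label{il:tor2} The sections of $\lfloor k(K_X+\Delta)\rfloor$ are
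    exactly the sections $s$ of $k(K_Z+D)$ with
    $\lambda_\nu(s)\ge c_{X,\Delta}(\nu)$ for all toroidal $\nu$.
  \end{enumerate}
\end{lem}
\begin{proof}
  A section $s$ of $\lfloor k(K_X+\Delta)\rfloor$ satisfies
  $\lambda_\nu(s)\ge A_{X,\Delta}(\nu)>0$ for all $\nu$, and is thus a section
  of $k(K_Z+D)$.  Given $\nu$ with centre in $D$, ampleness allows us to choose
  $s$ so that equality holds.  Then
  $$
  A_{X,\Delta}(\nu)=\lambda_\nu(s)\ge A_{Z,D}(\nu)
  +\textstyle\sum_j\lambda_{D_j}(s)\cdot\nu(D_j)>A_{Z,D}(\nu).
  $$
  Since $A_{Z,D}(\nu)$ is a non-negative integer, \ref{il:tor1} follows, and so
  does \ref{il:tor2}.
\end{proof}

The following observation is where standard coefficients matter.

\begin{lem}\label{lem:comp}
  Let $(X_i,\Delta_i)$ be standard pairs birational to $Z$ such that the
  functions $c_i:=c_{X_i,\Delta_i}$ converge pointwise to $c$ on the set of
  toroidal valuations.  Let $b$ be a function on this set with $b\ge c$ and
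  $b(\nu)\ge\eta\cdot\nu(D)$ for some $\eta>0$.  Then $b\ge c_i$ for all
  $i\gg0$.
\end{lem}
\begin{proof}
  Only the finitely many $\nu$ with $b(\nu)<1$ need to be considered.  If
  $c(\nu)>0$, then $c_i(\nu)=c(\nu)$ for $i\gg0$.  If $c(\nu)=0$, then
  $c_i(\nu)<b(\nu)$ for $i\gg0$.
\end{proof}

\begin{defn}[Frame]
  A \emph{frame} consists of $(Z,D)$ as above, a number $m$ and a subspace
  $V\subseteq H^0\bigl(Z,m(K_Z+D)\bigr)$ with the following properties.
  \begin{enumerate}
  \item The fixed part $F$ of $|V|$ is supported on $D$.  The moving part $H$ is
    basepoint free and embeds $U$.
  \item The divisor $H-\sum g_jD_j$ is ample for suitable rational numbers
    $g_j>0$.
  \end{enumerate}
  A standard pair is \emph{framed} if $U$ is an open subset of
  $X\setminus\supp\Delta$ and if
  $V\subseteq H^0\bigl(X,\lfloor m(K_X+\Delta)\rfloor\bigr)$.
\end{defn}

\part{Limits of K\"ahler-Einstein metrics}\label{part:1}

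\section{The defect controls the curvature}\label{sec:curv}

In Part~\ref{part:1} we fix a frame.  In this section and the next,
$(X,\Delta)$ is a framed standard pair with K\"ahler-Einstein metric $\omega$.

\subsection{Approximation by orbifold metrics}

\begin{construction}[Orbifold models]\label{cons:orb}
  We follow an argument of Xu, see \cite[Sect.~3]{LT19}.  The orbifold locus of
  $(X,\Delta)$ is a smooth Deligne-Mumford stack with quasi-projective coarse
  space.  By \cite[Thms.~4.4 and 5.3]{Kre09}, it embeds into a smooth, proper
  stack $\mathcal P$ with projective coarse space.  Resolving the singularities
  of its closure in $\mathcal P\times X$ gives a projective orbifold
  $\pi:\what X\to X$ that agrees with $(X,\Delta)$ over the orbifold locus.
  Further blowing up outside $U$ gives a second model, on which the map to $Z$
  is a morphism.
\end{construction}

Let $\what X$ be either model, with an orbifold K\"ahler form $\what\omega$.  A
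Fubini-Study metric on $K_X+\Delta$ defines a volume form $\mu_0$ on $U$ such
that $\omega_0:=dd^c\log\mu_0$ is smooth and semipositive on $\what X$.  Write
$\mu_0=\prod|\tau_j|^{2e_j}\cdot\what\mu$, where $\what\mu$ is a smooth volume
form, the sections $\tau_j$ define the $\pi$-exceptional divisors $E_j$, and
$e_j>-1$.  For $t>0$, the theorem of Aubin and Yau gives an orbifold K\"ahler
metric
$$
\omega_t=\omega_0+t\,\what\omega+dd^c\phi_t \quad\text{with}\quad
\omega_t^n=e^{\phi_t}\prod(|\tau_j|^2+t)^{e_j}\cdot\what\mu.
$$

\begin{fact}[\cite{EGZ09,Pau08}, see also \cite{Gue16}]\label{fact:approx}
  As $t\to0$, the functions $\phi_t$ stay uniformly bounded.  They converge to
  $\log(\omega^n/\mu_0)$ in $\mathcal C^\infty_{\mathrm{loc}}(U)$.  \qed
\end{fact}

The references treat manifolds.  Their proofs apply here because the uniform
estimate can be carried out on a resolution of the coarse space, while the
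remaining estimates use the maximum principle in a chart.

\begin{lem}\label{lem:L1}
  The forms $\rho_t:=\Ric\omega_t+\omega_t$ satisfy
  $\|\rho_t\|_1:=\int|\rho_t|_{\omega_t}\,\omega_t^n\to0$.
\end{lem}
\begin{proof}
  We have $\rho_t=t\,\what\omega-\sum e_j\theta_{j,t}$, where
  $\theta_{j,t}\in c_1(E_j)$ is the sum of the curvature form of $\sO(E_j)$ and
  $dd^c\log(|\tau_j|^2+t)$.  With $\chi_t:=t/(|\tau_j|^2+t)$, a direct
  computation gives $\theta_{j,t}\ge-C\chi_t\,\what\omega$.  Hence
  $$
  \|\theta_{j,t}\|_1\le n\cdot E_j\cdot[\omega_t]^{n-1}
  +2nC\int\chi_t\,\what\omega\wedge\omega_t^{n-1}.
  $$
  The first term tends to zero because $E_j$ is exceptional.  The total mass of
  $\what\omega\wedge\omega_t^{n-1}$ tends to $[\what\omega]\cdot[\omega_0]^{n-1}$.
  Since $\omega$ has bounded potentials, this equals
  $\int_U\what\omega\wedge\omega^{n-1}$, so that no mass escapes from $U$.  As
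  $\chi_t\le1$ tends to zero locally uniformly on $U$, the second term tends to
  zero as well.
\end{proof}

\subsection{Hermitian Yang-Mills metrics}

Consider the Higgs bundle $\mathscr E:=\sO\oplus\sT$ whose Higgs field
$\theta:\sO\to\sT\otimes\Omega^1$ is given by the identity.  A Hermitian metric
$g$ on $\sT$ defines the metric $1\oplus g$ on $\mathscr E$.  Let $\Phi(g)$ be
the trace-free part of the curvature of the connection
$\partial+\bar\partial+\theta+\theta^*$.  We identify $g$ with the form
$(n+1)\frac{i}{2\pi}\sum g_{k\bar l}\,dz_k\wedge d\bar z_l$.  For a K\"ahler
metric, $\Phi(g)$ is then, up to a fixed linear injection, the tensor
$$
R_{i\bar jk\bar l}+g_{i\bar j}\,g_{k\bar l}+g_{i\bar l}\,g_{k\bar j}.
$$
It vanishes exactly when the metric is hyperbolic.  Taking traces, we also see
that $|\Lambda_{\omega_t}\Phi(\omega_t)|\le C|\rho_t|$.

\begin{prop}[Curvature estimate]\label{prop:CW}
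  There is a constant $C_n$ such that
  $$
  \int_U|\Phi(\omega)|^2\,\omega^n\le C_n\cdot\delta(X,\Delta).
  $$
\end{prop}

The Chern-Weil formula for $\omega_t$ does not suffice to prove this, because
$\rho_t$ is only known to be small in $L^1$.  We therefore replace $\omega_t$ by
a Hermitian Yang-Mills metric and show that the two have the same limit.

\begin{proof}
  Use the first model of Construction~\ref{cons:orb}.

  \smallskip\noindent\emph{Step 1: Stability.}  At each point, the components of
  $\theta$ and their adjoints generate $\End\mathscr E$.  Consequently, there is
  a number $c_n>0$ with $|[\theta,p]|^2\ge c_n$ for every orthogonal projection
  $p\ne0,\Id$, where norms refer to $\omega_t$.  By the Chern-Weil formula
  \cite[Lem.~3.2]{Sim88}, the slope of a proper, saturated Higgs subsheaf
  exceeds that of $\mathscr E$ by at most a positive multiple of
  $C\|\rho_t\|_1-c_n\int\omega_t^n$.  Thus $\mathscr E$ is $\omega_t$-stable for
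  small $t$.

  Simpson's theorem \cite[Thm.~1]{Sim88} holds on compact orbifolds with the
  same proof, cf.~\cite{ZZZ25}.  It yields a Hermitian Yang-Mills metric for
  which the two summands of $\mathscr E$ are orthogonal.  After a conformal
  change, we obtain a metric $g_t$ on $\sT$ with
  $\Lambda_{\omega_t}\Phi(g_t)=0$.  By \cite[Prop.~3.4]{Sim88},
  \begin{equation}\label{eq:CW}
    \int|\Phi(g_t)|^2\,\omega_t^n
    =C_n\bigl(2(n+1)\,c_2(\what X)-n\,c_1(\what X)^2\bigr)\cdot[\omega_t]^{n-2}.
  \end{equation}
  Since $\pi$ is an isomorphism of orbifolds in codimension two on $X$, the
  right side tends to $C_n\cdot\delta(X,\Delta)$.

  \smallskip\noindent\emph{Step 2: Convergence in measure.}  Let $M\in\End\sT$
  be the positive endomorphism that expresses $g_t$ in terms of $\omega_t$.  The
  equation for $g_t$ says that the mean curvature of $(\sT,g_t)$ is
  $-M-(\tr M)\Id$.  Put
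  $$
  f:=\frac{\tr M}{n} \quad\text{and}\quad
  e:=\frac{1}{n+1}\Bigl(\frac{\tr M^2}{\tr M}-\frac{\tr M}{n}\Bigr)\ge0.
  $$
  The Bochner formula for the holomorphic section $\theta$, whose squared norm
  is $\tr M$, and the curvature formula for $\det\sT$ give
  \begin{align}
    \square_{\omega_t}\log f &\ge f-1+e-|\rho_t|, \label{eq:B1}\\
    \square_{\omega_t}\log\det M &= n(f-1)+\tr_{\omega_t}\rho_t. \label{eq:B2}
  \end{align}
  Integrating \eqref{eq:B1} over regular superlevel sets of $f$ shows that
  $\int_{\{f>1\}}(f-1)\,\omega_t^n\le\|\rho_t\|_1$.  Integrating \eqref{eq:B2}
  shows that $\int(f-1)\,\omega_t^n\to0$.  Hence $\|f-1\|_1\to0$, and then
  $\|e\|_1\to0$ by \eqref{eq:B1}.  It follows that $M\to\Id$ in measure.

  \smallskip\noindent\emph{Step 3: Smooth convergence.}  On compact subsets of
  $U$, the metrics $\omega_t$ converge smoothly.  There, \eqref{eq:B1} and the
  Ahlfors lemma bound $f$ from above.  The functions $\log\det M$ are thus
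  locally bounded above, have locally bounded Laplacian by \eqref{eq:B2}, and
  tend to zero in measure.  By Harnack's inequality they are locally bounded.
  So the metrics $g_t$ are locally uniformly equivalent to $\omega$ and have
  bounded mean curvature.  The interior estimates of \cite[Prop.~1]{BS94} and
  elliptic regularity imply that $g_t\to\omega$ in
  $\mathcal C^\infty_{\mathrm{loc}}(U)$.  Now apply Fatou's lemma to
  \eqref{eq:CW}.
\end{proof}

\section{Uniform estimates}\label{sec:est}

Choose sections $\sigma_j$ defining the $D_j$ and metrics with $|\sigma_j|^2<1/e$.
Put $\ell:=\sum_j\log(-\log|\sigma_j|^2)$.  A basis $(s_k)$ of $V$ defines a
volume form $\mu_V:=(\sum|s_k|^2)^{1/m}$ on $U$, and
$\omega_V:=dd^c\log\mu_V$ is the pull-back of a multiple of the Fubini-Study
form.  For a suitable smooth function $u$ on $Z$ and small $\eta>0$, the form
$$
\mu:=e^{u-\eta\ell}\prod|\sigma_j|^{2g_j/m}\cdot\mu_V
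$$
has the property that $\omega_P:=dd^c\log\mu$ is a K\"ahler metric of Poincar\'e
type on $U$.  Observe that $\mu\le C\omega_P^n$ and $\omega_V\le C\omega_P$.

\begin{prop}[Compactness]\label{prop:est}
  There is a constant $C$, depending only on the frame, such that
  \begin{equation}\label{eq:volform}
    C^{-1}\mu\le\omega^n\le C\omega_P^n.
  \end{equation}
  The K\"ahler-Einstein metrics of all framed standard pairs form a relatively
  compact set of K\"ahler metrics in $\mathcal C^\infty_{\mathrm{loc}}(U)$.
\end{prop}
\begin{proof}
  All named constants will depend on the frame only.  The upper bound in
  \eqref{eq:volform} holds for every subsolution on $U$, by Fact~\ref{fact:sub}
  applied to universal covers of punctured polydiscs.

  Set $\psi:=\log(\omega^n/\mu)$, so that $\omega=\omega_P+dd^c\psi$.  Since the
  pair is framed, $\mu_V/\mu_0$ is bounded.  Therefore $\log(\mu_0/\mu)$ and
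  $\psi$ tend to $+\infty$ along $D$.  At a minimum of $\psi$ we have
  $\omega\ge\omega_P$.  This gives $\psi\ge-C_0$ and proves \eqref{eq:volform}.

  Next, use the second model of Construction~\ref{cons:orb}, on which $\omega_V$
  is smooth.  Put $\psi_t:=\phi_t+\log(\mu_0/\mu)$ and
  $f_t:=\tr_{\omega_t}\omega_V$.  Fact~\ref{fact:approx} implies that
  $\psi_t\ge-C_0-1$ for small $t$.  The Chern-Lu inequality and the identity
  $\omega_t=\omega_P+t\,\what\omega+dd^c\psi_t$ give
  $$
  \square_{\omega_t}\log f_t\ge-1-|\rho_t|-Cf_t \quad\text{and}\quad
  \square_{\omega_t}\psi_t\le n-C^{-1}f_t.
  $$
  For suitable $C_1$ and $C_2$, the function $Q_t:=\log f_t-C_1\psi_t$ therefore
  satisfies
  $$
  \square_{\omega_t}Q_t\ge f_t-C_2-|\rho_t|.
  $$
  Choose $C_3$ so that $Q_t>C_3$ forces $f_t\ge C_2+1$.  Since $Q_t\to-\infty$
  along $D$, its superlevel sets are relatively compact in $U$.  Integrating
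  over them, we find that $\{Q_t>C_3\}$ has volume at most $\|\rho_t\|_1$.  In
  the limit, Lemma~\ref{lem:L1} gives
  $$
  \log\tr_\omega\omega_V\le C_3+C_1\psi \quad\text{on }U.
  $$
  Together with \eqref{eq:volform}, this bounds $\psi$ and $\omega$ from both
  sides on every compact subset of $U$.  The Evans-Krylov and Schauder estimates
  for the equation $(\omega_P+dd^c\psi)^n=e^\psi\mu$ finish the proof.
\end{proof}

\section{The limit is a ball quotient}\label{sec:limit}

Part~\ref{part:1} culminates in the following statement.

\begin{thm}[Limits in a fixed frame]\label{thm:limit}
  Let $(X_i,\Delta_i)$ be framed standard pairs of volume at most $v$ whose
  defects tend to zero.  Assume that the functions $c_i:=c_{X_i,\Delta_i}$
  converge to $c$ on the set of toroidal valuations.  Then there are a lattice
  $\Gamma$ with $L_\Gamma^n\le v$, rational numbers $a_j\ge0$ and a crepant
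  birational morphism
  $$
  h:\bigl(Z,\textstyle\sum(1-a_j)D_j\bigr)\to(X_\Gamma,\Delta_\Gamma)
  $$
  such that the following holds, where $a(\nu):=\sum a_j\cdot\nu(D_j)$.
  \begin{enumerate}
  \item\label{il:lim1} For every toroidal valuation, $a(\nu)\ge c(\nu)$.
  \item\label{il:lim2} If $h$ does not contract $D_j$, then $a_j=c(D_j)>0$.
  \end{enumerate}
\end{thm}

The proof takes five steps.  By Proposition~\ref{prop:est}, we may assume that
the K\"ahler-Einstein metrics $\omega_i$ converge to a K\"ahler metric $\omega$
on $U$.  It satisfies \eqref{eq:volform}, and it is hyperbolic by
Proposition~\ref{prop:CW}.  Dominated convergence gives
\begin{equation}\label{eq:vollim}
  \lim\vol(X_i,\Delta_i)=\int_U\omega^n.
\end{equation}
Let $f:\widetilde U\to\bB^n$ be the developing map of $\omega$, and let
$\Gamma<\PU(n,1)$ be its holonomy group.  The Schwarz lemma shows that
$\omega\le C\omega_P$.

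\subsection*{Step 1: The class of the limit}

In a chart where $D=\{z_1\cdots z_k=0\}$, write
$\omega^n=e^\psi\,dV/|z_1\cdots z_k|^2$.  The function $\psi$ is
plurisubharmonic and bounded above, so it extends across $D$.  Let $a_j\ge0$ be
the order of $\omega^n$ along $D_j$ and set
$$
P:=K_Z+D-\sum a_jD_j.
$$

\begin{claim}\label{claim:class}
  We have $-C\ell-C\le\psi-\sum a_j\log|z_j|^2\le C$.  The $\bR$-divisor $P$ is
  big and nef.  For every smooth, closed $(1,1)$-form $\beta$ on $Z$,
  $$
  \int_U\omega^n=P^n \quad\text{and}\quad
  \int_U\beta\wedge\omega^{n-1}=[\beta]\cdot P^{n-1}.
  $$
\end{claim}
\begin{proof}
  For large $C$ and $N$, the function
  $\psi':=-\psi-C\ell+C|z|^2+N\sum\log|z_j|^2$ is plurisubharmonic, because
  $\omega\le C\omega_P$; here we use the local function
  $\sum\log(-\log|z_j|^2)$ for $\ell$.  It is bounded above by
  \eqref{eq:volform}.  Looking at $\psi+\psi'$, we see that $dd^c\psi'$ contains
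  $D_j$ with multiplicity $N-a_j$.  By Siu's decomposition, both
  $\psi-\sum a_j\log|z_j|^2$ and $\psi'-\sum(N-a_j)\log|z_j|^2$ are
  plurisubharmonic, hence bounded above.  This is the first assertion.

  Thus $\omega=\alpha+dd^c\xi$, with $\alpha\in c_1(P)$ smooth and
  $|\xi|\le C\ell+C$.  This positive current has no Lelong numbers, so $P$ is
  nef.  It remains to show that $\int_U dd^c\xi\wedge\Theta=0$ for every closed
  $(n-1,n-1)$-form $\Theta$ that is bounded with respect to $\omega_P$.  Take
  cut-off functions $\chi_k=\chi(\ell-k)$, whose $dd^c$ is uniformly bounded
  with respect to $\omega_P$.  Then
  $\int\chi_k\,dd^c\xi\wedge\Theta=\int\xi\,dd^c\chi_k\wedge\Theta$ tends to
  zero, since $\ell$ is integrable against $\omega_P^n$.
\end{proof}

By Claim~\ref{claim:class}, the form $\omega^n$ has order $A_{Z,D}(\nu)+a(\nu)$
along every valuation $\nu$.  On a toroidal model that extracts a given toroidal
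$\nu$, the plurisubharmonic weights of the $\omega_i^n$ converge to that of
$\omega^n$ in $L^1_{\mathrm{loc}}$.  Semicontinuity of Lelong numbers and
Fact~\ref{fact:KE} give
$$
a(\nu)\ge\limsup A_{X_i,\Delta_i}(\nu)\ge c(\nu).
$$
This proves \ref{il:lim1}.  Call $D_j$ \emph{essential} if $P^{n-1}\cdot D_j>0$.

\subsection*{Step 2: The limit near essential divisors}

\begin{claim}\label{claim:local}
  If $D_j$ is essential, then $a_j>0$.  If in addition $a_j=1/k$ with $k\in\bN$,
  then near a general point of $D_j$, the developing map extends to a locally
  biholomorphic map on the $k$-fold cover branched along $D_j$.
\end{claim}
\begin{proof}
  Take coordinates $(z,w)$ near a smooth point of $D$, with $D_j=\{z=0\}$, and
  let $\gamma$ be the holonomy of a loop around $D_j$.  Since
  $\omega\le C\omega_P$, the translation length of $\gamma$ is zero.  So
  $\gamma$ has a fixed point in $\bB^n$ or is parabolic.

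  \smallskip\noindent\emph{The elliptic case.}  We may assume that $\gamma$ is
  diagonal, with eigenvalues $e^{2\pi i\alpha_l}$ and $0\le\alpha_l<1$.  As $f$
  is bounded, its components are $z^{\alpha_l}h_l(z,w)$, with $h_l$ holomorphic
  across $z=0$.  By the maximum principle, $|f|$ stays away from one.  If two of
  the $\alpha_l$ are non-zero, the restrictions of $f$ to the slices
  $\{z=\mathrm{const}\}$ converge to a map of rank at most $n-2$ as $z\to0$.

  \smallskip\noindent\emph{The parabolic case.}  Write the ball as
  $\{r:=\operatorname{Im}\zeta-|\xi|^2>0\}\subset\bC\times\bC^{n-1}$, with
  $\gamma$ fixing infinity, so that $\omega_\bB=-(n+1)\,dd^c\log r$.  Then
  $\gamma$ preserves $r$ and, after conjugation, rotates or translates each
  $\xi_l$.  Pulled back by $f$, the function $r$ is single-valued and positive,
  with $-dd^cr=dd^c|\xi|^2$.  A positive superharmonic function has finite mass
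  near a puncture.  Hence the $\xi_l$ have finite Dirichlet integral near $z=0$
  for each $w$.  This excludes translations and shows that
  $\xi_l=z^{\alpha_l}h_l$ as before.  Now $\operatorname{Im}\zeta$ is
  single-valued, positive and pluriharmonic.  It is thus the sum of
  $-b\log|z|^2$ and a function that is pluriharmonic across $z=0$.  We have
  $b>0$, for otherwise $\gamma$ would have a fixed point.  So $r\to\infty$ as
  $z\to0$, while its $w$-derivatives stay bounded.  The restrictions of $\omega$
  to the slices therefore tend to zero.

  \smallskip\noindent\emph{Degenerate slices.}  Suppose that the restrictions of
  $\omega^{n-1}$ to the slices tend to zero.  We show that $D_j$ is not
  essential.  Choose a convex function $\chi$ that is constant on $(-\infty,-2]$
  and equals the identity on $[-1,\infty)$.  With $x:=\log|\sigma_j|^2$ and
  $\beta_j:=-dd^cx|_U$, the forms
  $$
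  \bigl(1-\chi'(x/R)\bigr)\beta_j+R^{-1}\chi''(x/R)\,dx\wedge d^cx
  $$
  are smooth representatives of $c_1(D_j)$.  Integrate against $\omega^{n-1}$
  and let $R\to\infty$.  Up to terms that tend to zero, each chart contributes
  at most a constant times an average of the slice integrals of $\omega^{n-1}$,
  taken over slices with $\log|z|^2\le-R+C$.  These integrals tend to zero by
  dominated convergence, as $\omega\le C\omega_P$.  Claim~\ref{claim:class}
  gives $P^{n-1}\cdot D_j=0$.

  \smallskip\noindent\emph{Conclusion.}  If $D_j$ is essential, then $\gamma$ is
  therefore elliptic, and we may assume $\alpha_2=\dots=\alpha_n=0$.  The
  Jacobian of $f$ is holomorphic if $\alpha_1=0$, and is $z^{\alpha_1-1}$ times
  a holomorphic function otherwise.  Its order along $D_j$ is $a_j-1$.  Hence
  $a_j>0$ and $a_j\equiv\alpha_1$ modulo $\bZ$.  If $a_j=1/k$, then $f$ is
  holomorphic in $(z^{1/k},w)$, with Jacobian of order zero.
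\end{proof}

\subsection*{Step 3: The cone angles are standard}

\begin{claim}\label{claim:angle}
  If $D_j$ is essential, then $a_j=c(D_j)$.  In particular, $1/a_j\in\bN$.
\end{claim}
\begin{proof}
  Suppose that $a_j>c(D_j)$.  We will produce more pluricanonical forms on the
  $X_i$ than \eqref{eq:vollim} allows.  Let $D'$ be the sum of the inessential
  components.  By Claim~\ref{claim:local}, only finitely many toroidal
  valuations satisfy $\nu(D')=0$ and $a(\nu)<2$.  Let $\pi:Y\to Z$ be a
  projective toroidal resolution on which all of them are divisors.  Let $G$ be
  the sum of $\pi^*D'$ and all exceptional divisors, so that
  $(\pi^*P)^{n-1}\cdot G=0$.  Put $N:=2/a_j$.  For small $t>0$, consider
  $$
  P_t:=\pi^*(P+tD_j)-tNG \quad\text{and}\quad
  b(\nu):=a(\nu)-t\cdot\nu(D_j)+tN\cdot\nu(G).
  $$
  If $t\le a_j/2$, then
  $b(\nu)\ge\frac12a(\nu)+tN\cdot\nu(D')\ge\eta\cdot\nu(D)$ for some $\eta>0$.
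  We check that $b\ge c$.
  \begin{itemize}
  \item If $a(\nu)\ge2$, then $b(\nu)\ge1\ge c(\nu)$.
  \item If $a(\nu)<2$ and $\nu(G)\ge1$, then $\nu(D_j)\le N$ and
    $b(\nu)\ge a(\nu)\ge c(\nu)$.
  \item If $a(\nu)<2$ and $\nu(G)=0$, then $\nu$ is a component of $D$, by the
    choice of $Y$.  Here $b(\nu)=a(\nu)$ unless $\nu=D_j$, and
    $b(D_j)=a_j-t\ge c(D_j)$ for small $t$.
  \end{itemize}
  Lemma~\ref{lem:comp} shows that $b\ge c_i$ for $i\gg0$.  Sections $s$ of
  $\lfloor kP_t\rfloor$ are logarithmic $k$-canonical forms with
  $\lambda_\nu(s)\ge b(\nu)$.  Hence \ref{il:tor2} gives
  $\vol(X_i,\Delta_i)\ge\vol(P_t)$ for $i\gg0$.  But $\vol(P_t)>P^n$ for small
  $t$, by \ref{il:diff}.  This contradicts \eqref{eq:vollim} and
  Claim~\ref{claim:class}.
\end{proof}

\subsection*{Step 4: Inverting the developing map}

Consider the space of germs of meromorphic maps from $\bB^n$ to $Z$.  A local
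inverse of $f$, followed by the projection to $U$, is such a germ.  These germs
form a connected open set $\Omega'$.  Let $\Omega$ be the connected component
that contains $\Omega'$.  It comes with a locally biholomorphic map
$q:\Omega\to\bB^n$ and a meromorphic map $p:\Omega\dashrightarrow Z$.  The group
$\Gamma$ acts on $\Omega$, the map $q$ is equivariant, and $p:\Omega'\to U$ is a
Galois covering with group $\Gamma$.  We note three properties.

First, $\Omega\setminus\Omega'$ is a proper analytic subset.  Indeed, the locus
where $p$ is holomorphic and locally biholomorphic with values in $U$ is the
complement of such a subset, and hence connected.  On this locus
$p^*\omega=q^*\omega_\bB$ by real analyticity.  Continuation along paths shows
that it equals $\Omega'$.

Second, by Claims~\ref{claim:local} and \ref{claim:angle}, the space $\Omega$
contains a branched cover of order $1/a_j$ of a neighbourhood of a general point
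of each essential $D_j$.

Third, $\Omega$ is Stein.  Meromorphic functions on a Riemann domain extend to
its envelope of holomorphy, see \cite[Chap.~3]{JP00}.  The envelope of $\Omega$
again lies over $\bB^n$, so it equals $\Omega$ by maximality.

\begin{claim}\label{claim:max}
  The largest subsolution $\mu_\Omega$ on $\Omega$ equals $q^*\omega_\bB^n$
  almost everywhere.
\end{claim}
\begin{proof}
  The form $\mu_\Omega$ is $\Gamma$-invariant and descends to a subsolution
  $\mu_U\ge\omega^n$ on $U$.  It is bounded by $C\omega_P^n$.  By the second
  property, it is bounded by $C|z|^{2a_j-2}dV$ near general points of each
  essential $D_j$.  Thus $dd^c\log\mu_U$ extends to a closed positive current in
  the class of $P+G$, where $G$ is the sum of the $a_jD_j$ over the inessential
  components.  Items \ref{il:mass} and \ref{il:null} give
  $$
  \int_U\mu_U\le\int_U(dd^c\log\mu_U)^n\le\vol(P+G)=P^n=\int_U\omega^n.
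  $$
  Hence $\mu_U=\omega^n$ almost everywhere, and the first property applies.
\end{proof}

\begin{claim}\label{claim:ball}
  The map $q:\Omega\to\bB^n$ is biholomorphic.
\end{claim}
\begin{proof}
  Let $d\le1$ be the Euclidean boundary distance of the Riemann domain $\Omega$.
  By Oka's theorem, $x:=-\log d$ is plurisubharmonic.  Its gradient has length
  $1/d$ almost everywhere.  The function $\phi:=x+e^{-x}+|q|^2$ is then
  plurisubharmonic, with $dd^c\phi\ge e^{-x}\,dx\wedge d^cx+dd^c|q|^2$.  For
  positive constants $\kappa$ and $\kappa'$, we obtain
  $$
  (dd^c\phi)^n\ge\frac{\kappa}{d}\,dV\ge\kappa'e^\phi\,dV.
  $$
  So $\kappa'e^\phi dV$ is a subsolution, and Claim~\ref{claim:max} gives
  $d\ge C^{-1}(1-|q|^2)^{n+1}$.  The boundary distance is thus bounded below
  over every compact subset of $\bB^n$.  It follows that $q$ is a covering map.
\end{proof}

\subsection*{Step 5: End of proof}

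By Claim~\ref{claim:ball}, the group $\Gamma$ acts by deck transformations on
the open subset $\Omega'$ of $\bB^n$, and is therefore discrete.  The manifold
$U=\Omega'/\Gamma$ is open and of full measure in $\bB^n/\Gamma$.  It has finite
volume, so $\Gamma$ is a lattice.

Sections of $kL_\Gamma$ that vanish at the cusps have bounded norm.  By
\eqref{eq:volform}, their restrictions to $U$ extend to sections of $k(K_Z+D)$.
The inclusion $U\subset X_\Gamma$ is therefore given by a birational map
$h:Z\dashrightarrow X_\Gamma$.  Computing the order of $\omega^n$ from
Fact~\ref{fact:BB} and from Step~1, we get
$$
A_{X_\Gamma,\Delta_\Gamma}(\nu)=A_{Z,D}(\nu)+a(\nu)\quad\text{for all }\nu.
$$
In particular, the $a_j$ are rational, and $P$ and $L_\Gamma$ have the same
pull-back to a common resolution.  Since $L_\Gamma$ is ample, $h$ is a morphism.
It is crepant and contracts $D_j$ exactly when $D_j$ is inessential.  Now
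\ref{il:lim2} follows from Claims~\ref{claim:local} and \ref{claim:angle}, and
$L_\Gamma^n\le v$ follows from \eqref{eq:vollim}.  \qed

\part{Applications}\label{part:2}

\section{Deforming framed pairs}\label{sec:deform}

A \emph{family of frames} over a smooth, irreducible, affine variety $T$ is a
projective pair $(\cZ,\cD)$ that has simple normal crossings over $T$ and whose
strata have irreducible fibres, together with a family of linear systems $V_t$
that make all fibres into frames.  We require that the coefficients of the fixed
part $F$ do not depend on $t$.  Toroidal valuations of different fibres are then
canonically identified.

\begin{prop}[Change of frame]\label{prop:deform}
  Let $(X_0,\Delta_0)$ be a standard pair that is framed by the fibre over
  $0\in T$.  If $n\ge3$, assume that it is simple in codimension two.  Then, for
  every $t$ in a dense open subset of $T$, there is a standard pair
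  $(X_t,\Delta_t)$, framed by the fibre over $t$, that has the same volume, the
  same defect, and the same function $c$ on toroidal valuations.
\end{prop}

\begin{proof}
  Write $A:=A_{X_0,\Delta_0}$.

  \smallskip\noindent\emph{Step 1: Construction.}  By \cite[Prop.~2.36]{KM98},
  only finitely many valuations centred outside $U_0$ satisfy $A(\nu)\le1$.
  They are toroidal by \ref{il:tor1}.  Let $\cY\to\cZ$ be a projective toroidal
  resolution that extracts all of them.  Denote its boundary components by
  $\cD_\nu$, and set
  $$
  \cB:=\sum\max\{0,1-A(\nu)\}\cdot\cD_\nu.
  $$
  By \ref{il:tor2}, the pair $(X_0,\Delta_0)$ is the canonical model of
  $(Y_0,B_0)$.  The volumes and log plurigenera of the klt pairs $(Y_t,B_t)$ are
  independent of $t$, by \cite[Thm.~1.8]{HMX13}.  Thus log pluricanonical forms
  extend from each fibre to $\cY$.  The relative canonical model $\cX\to T$,
  which exists by \cite{BCHM10}, is flat, and its fibres are the canonical
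  models $(X_t,\Delta_t)$ of the $(Y_t,B_t)$.

  Because forms extend, the map $\cY\dashrightarrow\cX$ is an isomorphism near
  the generic point of every prime divisor of every $X_t$.  So $\cD_\nu$ is
  contracted in one fibre if and only if it is contracted in $\cX$.  It follows
  that the pairs $(X_t,\Delta_t)$ are standard and all have the same function
  $c$.  Since $(X_0,\Delta_0)$ is framed, we have $\nu(F)\ge m\cdot A(\nu)$ for
  all toroidal $\nu$.  Hence $V_t$ consists of sections of
  $\lfloor m(K_{Y_t}+B_t)\rfloor$.  As $V_t$ embeds $U_t$ without base points,
  $U_t$ is open in $X_t$ and the pair $(X_t,\Delta_t)$ is framed.

  \smallskip\noindent\emph{Step 2: Reduction to Euler numbers.}  The defect is
  constant on a dense open subset of $T$.  After base change to a smooth curve
  that passes through $0$ and meets this subset, we may assume that $T$ is a
  curve.  Embed $\cX$ by a multiple of the log canonical divisor and cut with
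  $n-2$ general hyperplanes.  This gives a family of orbifold surfaces $S_t$.
  By the normal bundle sequence and the Gauss-Bonnet formula, the defect of
  $(X_t,\Delta_t)$ is determined by its volume and the orbifold Euler number of
  $S_t$.  This holds for $t=0$ and for almost all other $t$.  It therefore
  suffices to show that the topological type of the orbifolds $S_t$ is constant
  near $t=0$.

  If $n=2$, this is clear, because $Y_t\to X_t$ is a morphism that contracts a
  fixed set of boundary components.

  \smallskip\noindent\emph{Step 3: Simultaneous resolution.}  Assume $n\ge3$.
  Run a minimal model program for $(\cY,\cB)$ over $T$, ending with a crepant
  morphism $(\cY',\cB')\to\cX$.  The pair $(\cY',\cB'+Y'_0)$ is plt.  So $Y'_0$
  is normal and, by adjunction, all its prime divisors satisfy $A\le1$.
  Conversely, a valuation with $A\le1$ is a divisor on $Y_0$ that is not
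  contained in the stable base locus of $K_{Y_0}+B_0$, hence not in that of
  $K_\cY+\cB$.  The map $\cY\dashrightarrow\cY'$ is an isomorphism near its
  generic point.  Consequently, $Y'_0\to X_0$ extracts exactly the valuations
  with $A\le1$, and the strict transform $\cD'_\nu$ of the corresponding
  $\cD_\nu$ cuts out the prime divisor $\nu$ on $Y'_0$ with multiplicity one.

  Now we use simplicity.  Start from the log resolution that it provides.  The
  remaining valuations with $A\le1$ and centre of codimension two are extracted
  by repeatedly blowing up intersections of two boundary components.  The result
  agrees with $Y'_0$ away from a subset of codimension three in $X_0$.  Away
  from this subset, $Y'_0\to X_0$ is therefore a log resolution.

  Let $S'_t\subset Y'_t$ be the preimage of $S_t$.  Let $C_t\subset S'_t$ be the
  curve cut out by those $\cD'_\nu$ that are exceptional over $\cX$ or appear in
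  $\cB'$.  By Bertini's theorem, $S'_0$ is smooth, and these divisors cut out
  smooth curves that cross normally.  So $(S'_t,C_t)$ is a family of snc pairs
  near $t=0$, and is differentiably trivial there.

  A component of $C_t$ is contracted in $S_t$ if and only if its degree is zero,
  a condition that does not depend on $t$.  No other curve is contracted for $t$
  near $0$.  Indeed, such a curve would lie in a small neighbourhood of the
  exceptional set of $S'_0$, and hence be homologous to a combination of the
  contracted components of $C_t$.  It meets each of them non-negatively.  Their
  intersection matrix is negative definite, so all coefficients would be
  non-positive, which is absurd.  The topological type of $S_t$ is thus constant.
\end{proof}

\section{Proof of Theorems~\ref*{thm:main} and \ref*{thm:fixed}}\label{sec:proof}

In the setting of Theorem~\ref{thm:fixed}, choose an snc compactification
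$(Z,D)$ of $U$.  All volumes are then bounded by $v:=\vol(K_Z+D)$.  Given the
finiteness in Fact~\ref{fact:BB}, both theorems reduce to the following
assertion.  If $(X_i,\Delta_i)$ is a sequence of pairs as in the theorem whose
defects tend to zero, then infinitely many of them are fillings of a quotient
$\bB^n/\Gamma$ with $L_\Gamma^n\le v$.  We pass to subsequences freely.

\subsection*{Step 1: Finding a family of frames}

By \cite[Thm.~1.3]{HMX14}, there is a number $m=m(n)$ such that each space
$V_i:=H^0\bigl(X_i,\lfloor m(K_{X_i}+\Delta_i)\rfloor\bigr)$ defines a
birational map.

\subsubsection*{Setting of Theorem~\ref{thm:main}}

As the volumes are bounded, the pairs are log birationally bounded, by
\cite[Lem.~2.3.4 and Thm.~3.1]{HMX13}.  This means that there are a projective
family $(\cZ,\cD)\to T$ of finite type, points $t_i\in T$ and birational maps
$Z_{t_i}\dashrightarrow X_i$ such that $D_{t_i}$ contains the exceptional
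divisors and the strict transform of $\Delta_i$.  By Noetherian induction, we
may assume that $T$ is irreducible and that the sequence $(t_i)$ is
\emph{generic}: each proper closed subset contains $t_i$ for finitely many $i$
only.  We may therefore shrink $T$ at will.

Take a log resolution of the generic fibre and add the exceptional divisors to
$\cD$.  Then $V_i$ is a space of sections of $m(K_{Z_{t_i}}+D_{t_i})$.  Replace
$T$ by a subvariety of a Grassmann bundle in which a subsequence of the points
$(t_i,V_i)$ is generic.  The $V_i$ now belong to a family.  On the generic
fibre, resolve the base locus and write the moving part as the sum of an ample
and an effective $\bQ$-divisor.  Enlarge $\cD$ so that it contains this
effective divisor, the fixed part, the exceptional divisors, and the locus where
the moving part is not an embedding.  Resolve again, with centres in $\cD$.
After shrinking $T$ and an \'etale base change, we obtain a family of frames.

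Log pluricanonical forms of $(X_i,\Delta_i)$ are regular on $U_{t_i}$, and $V_i$
embeds $U_{t_i}$ without base points.  By Zariski's main theorem, $U_{t_i}$ is
open in $X_i$, and it is disjoint from $\Delta_i$ by construction.  So
$(X_i,\Delta_i)$ is framed by the fibre over $t_i$.

\subsubsection*{Setting of Theorem~\ref{thm:fixed}}

Here we can take $T$ to be a point.  In any finite-dimensional space of
sections, the Newton polyhedra along the strata of $D$ are constant outside
finitely many proper subspaces.  By induction on the dimension, sections of
$m(K_Z+D)$ give only finitely many functions $\nu\mapsto\lambda_\nu(s)$ on the
toroidal valuations.  By \ref{il:tor2}, only finitely many spaces $V_i$ occur.
We may assume that they are all equal, and modify $(Z,D)$ as above.

\subsection*{Step 2: Finding the lattice}

The set of toroidal valuations is countable, so we may assume that the functions
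$c_i:=c_{X_i,\Delta_i}$ converge on it, with limit $c$.  If $t\in T$ is very
general, Proposition~\ref{prop:deform} moves the whole sequence into the frame
over $t$, without changing volumes, defects or the functions $c_i$.  If $T$ is a
point, there is nothing to move.  Theorem~\ref{thm:limit} then yields a lattice
$\Gamma$ with $L_\Gamma^n\le v$, rational numbers $a_j$ that satisfy
\ref{il:lim1} and \ref{il:lim2}, and a crepant birational morphism
$$
h:\bigl(Z_t,\textstyle\sum(1-a_j)D_{j,t}\bigr)\to(X_\Gamma,\Delta_\Gamma).
$$
There are countably many possibilities for $\Gamma$, up to conjugation, and for
the $a_j$.  For each of them, the set of $t$ for which such a morphism exists is
a countable union of constructible sets.  One of these constructible sets must
be dense, and thus contains $t_i$ for all $i\gg0$.  Whether $h$ contracts $D_j$
is decided by an intersection number, so \ref{il:lim2} holds on these fibres as
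well.

\subsection*{Step 3: End of proof}

Write $L:=L_\Gamma$ and $A:=A_{X_\Gamma,\Delta_\Gamma}$.  Let $\mathfrak m$ be
the ideal sheaf of the set of cusps, and let $p$ be the number of cusps.  Choose
$k_0$ such that $k_0L$ is very ample.  The $r$-th power of the ideal of $p$
points in projective space is generated in degree $pr$ and imposes independent
conditions in that degree.  Consequently, there is a number $\eta>0$ such that
for all large and divisible $k$ and every ideal sheaf $\mathfrak a$,
$$
\mathfrak a\supseteq\mathfrak m^{\lceil\eta k\rceil}\quad\Longrightarrow\quad
\mathfrak a\otimes\sO\bigl(\tfrac k2L\bigr)\text{ is globally generated.}
$$
Let $D^0$ be the sum of the components with $a_j=0$.  They are log canonical
places of $(X_\Gamma,\Delta_\Gamma)$, so $h$ maps them to cusps.  By
\ref{il:lim2}, \ref{il:lim1} and Lemma~\ref{lem:comp}, the following holds for
all $i\gg0$.
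\begin{itemize}
\item If $h$ does not contract $D_j$, then $c_i(D_j)=a_j>0$.
\item For every toroidal $\nu$, we have $c_i(\nu)\le A(\nu)+\eta\cdot\nu(D^0)$.
\end{itemize}
Fix such an index $i$, and use the fibre over $t_i$ to identify the function
fields of $X_i$ and $X_\Gamma$.  By the first item, every prime divisor of
$X_\Gamma$ is a divisor on $X_i$, with the same coefficient in both boundaries.
For $k$ large and divisible, \ref{il:tor2} therefore gives
$$
H^0\bigl(X_i,\,k(K_{X_i}+\Delta_i)\bigr)
=H^0\bigl(X_\Gamma,\,\mathfrak a\otimes\sO(kL)\bigr).
$$
Here $\mathfrak a$ is the ideal of functions $u$ with
$\nu(u)\ge k\bigl(c_i(\nu)-A(\nu)\bigr)$ for each of the finitely many prime
divisors $\nu\subset X_i\setminus U_{t_i}$.  Since
$\nu(\mathfrak m)\ge\nu(D^0)$, the second item implies that
$\mathfrak a\supseteq\mathfrak m^{\lceil\eta k\rceil}$.

The linear system on the left embeds $X_i$.  The one on the right embeds the
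blow-up of $X_\Gamma$ in $\mathfrak a$, because
$\mathfrak a\otimes\sO(\frac k2L)$ is globally generated and $\frac k2L$ is very
ample.  Hence $X_i$ is the blow-up of an ideal that is trivial away from the
cusps.  The boundaries agree over $\bB^n/\Gamma$, so $(X_i,\Delta_i)$ is a
filling.  \qed

\section{Sharpness of the results}\label{sec:ex}

\subsection{Every lattice occurs}

The following construction is classical, cf.~\cite{HS96,BG22}.

\begin{example}[Fillings of small defect]\label{ex:fill}
  Let $\Gamma$ be a neat lattice that is not co-compact.  The toroidal
  compactification $X\to X_\Gamma$ is smooth, its boundary $E$ is a disjoint
  union of Abelian varieties, and $-E$ is relatively ample.  For $k\gg0$, the
  pair $\bigl(X,(1-\frac1k)E\bigr)$ is thus a filling, of volume less than
  $L_\Gamma^n$.  Its total Chern class is
  $c\bigl(\sT_X(-\log E)\bigr)\cdot(1+\frac1kE)$.  The logarithmic Chern classes
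  vanish on $E$ and satisfy the Miyaoka-Yau equality, by proportionality
  \cite{Mum77,Mok12}.  Therefore
  $$
  \delta\bigl(X,(1-\tfrac1k)E\bigr)=\frac{n}{k^n}\cdot(-E|_E)^{n-1},
  $$
  which is positive and tends to zero.  For an arbitrary lattice with cusps,
  apply this to a neat normal subgroup of finite index and divide by the
  quotient group.
\end{example}

\subsection{The bound on the volume is necessary}

\begin{example}[Klt surfaces of small defect that are not fillings]\label{ex:volume}
  Let $r\ge5$ be a prime, $\zeta:=e^{2\pi i/r}$ and $p:=\lfloor r/4\rfloor$.
  Choose a positive number $\alpha\in\bZ[\zeta+\zeta^{-1}]$ whose other
  conjugates are negative.  The unitary group of the form
  $|x_1|^2+|x_2|^2-\alpha|x_3|^2$ over $\bZ[\zeta]$ is a co-compact lattice.  It
  contains $g:=\operatorname{diag}(\zeta^p,\zeta^{p+1},1)$.  Let $Y$ be the
  quotient of $\bB^2$ by the principal congruence subgroup of a large prime
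  level $N$, and set $X:=Y/\langle g\rangle$.

  An element congruent to $g$ has three distinct eigenvalues, so $g$ has
  isolated fixed points on $Y$.  Hence $X$ is klt, $K_X$ is ample and
  $\delta(X)=0$.  As $N\to\infty$, the injectivity radius of $Y$ tends to
  infinity.  So does the distance between fixed points, since two lifts of $g$
  differ by an element of the congruence subgroup.  By the volume estimate of
  \cite{HT99}, there are numbers $\kappa_N\to\infty$ such that every curve
  $C'\subset Y$ satisfies
  \begin{equation}\label{eq:sesh}
    K_Y\cdot C'\ge\kappa_N\sum_{g(y)=y}\operatorname{mult}_yC'.
  \end{equation}
  The Schwarz lemma gives $2g(C')-2\ge\frac23K_Y\cdot C'$ for the geometric
  genus.  For $N\gg0$, the Riemann-Hurwitz formula then shows that $X$ contains
  no curve of geometric genus zero or one.

  The image of the origin is a singular point of type $\frac1r(p,p+1)$.  Let
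  $\pi:X'\to X$ be its weighted blow-up with weights $\frac1r(p,p+1)$.  The
  exceptional curve $E$ carries two quotient points, of orders $p$ and $p+1$,
  and
  $$
  K_{X'}=\pi^*K_X-\Bigl(1-\frac{2p+1}{r}\Bigr)E,\qquad E^2=-\frac{r}{p(p+1)}.
  $$
  By \eqref{eq:sesh}, the divisor $K_{X'}$ is ample once $N$ is large compared
  to $r$.  Comparing orbifold Euler numbers, we find
  $$
  \delta(X')=6\Bigl(\frac1p+\frac1{p+1}-\frac1r\Bigr)
  +2\Bigl(1-\frac{2p+1}{r}\Bigr)^2\frac{r}{p(p+1)}.
  $$
  This is positive and tends to zero as $r\to\infty$.

  Suppose that $X'$ were a filling of some $\bB^2/\Gamma$.  Since
  $\delta(X')>0$, there would be a cusp.  Cusps are log canonical but not klt,
  so the fibre over it would be a non-empty union of curves of geometric genus
  at most one.  The only such curve on $X'$ is $E$.  But $E$ contracts to a klt
  point, a contradiction.
\end{example}

\end{document}
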